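\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oA}{\overline{A}}

\begin{document}
\title[Varieties dominating a general curve]{Projective normality of
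varieties dominating a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A variety $X\subset \PP^n$ is {\em projectively normal} if its homogeneous
coordinate ring is integrally closed. Every complex projective variety has a
birational model with this property. We consider three problems: (1) whether
the model can be found in a projective space whose dimension depends only on
the dimension of the variety, (2) whether this becomes possible if $X$ is
only required to dominate the given variety, and (3) how far from
projectively normal a subvariety of a fixed $\PP^n$ must be in order to
dominate a very general curve $C$ of large genus $g$.

The answer to (1) and (2) is negative. A projectively normal $X\subset \PP^n$
of any dimension and any degree which dominates $C$ satisfies
$g\le 103\cdot 50^{n-1}$. For (3) we find the exact orders of growth. If
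$n\ge 3$ is fixed, the least possible degree of a conductor element is of
order $g^{1/(n-1)}$, and the least possible length of the deficiency module
is of order $g^{(n+1)/(n-1)}$. The lower bounds also hold for modular curves
and for arbitrary positive gradings.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the number of variables needed to write down a
projectively normal model of a variety. A complex projective variety of
dimension $m$ is birational to a hypersurface in $\PP^{m+1}$ and to a smooth
subvariety of $\PP^{2m+1}$. By a theorem of O. Zariski \cite{Za}, it is also
birational to a projectively normal variety. Zariski's model is a high
Veronese embedding of the normalization, and it comes with no bound on the
ambient dimension. For complete intersections, determinantal varieties and
all other arithmetically Cohen-Macaulay varieties, projective normality is
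the same as normality. Thus the first case of the problem of bounding the
ambient dimension asks whether every surface is birational to a normal
surface in $\PP^3$.

\vskip 2mm
That case has just been settled in the preprint \cite{NM}, which is the
closest earlier work known to us. It is shown there, among other things, that
a smooth complete intersection $D$ of ten quadrics in $\PP^{11}$ is not the
image of a smooth plane curve, so that $D\times \PP^1$ has no normal model in
$\PP^3$. The proof rests on special properties of maps defined on plane
curves. In \cite{NM}, Remark 2.3, it is suggested that the argument might be
adapted to complete intersection surfaces with isolated singularities in a
fixed projective space. Our aim is to solve the problem in every $\PP^n$ and
in every dimension, with no assumption on the equations or on the depth. We
prove that a projectively normal subvariety of $\PP^n$ can dominate a very
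general curve of large genus $g$ only if $n$ is at least a constant times
$\log g$ (see Theorem \ref{normal} and Corollaries \ref{models} and
\ref{acm}). We deduce this from an inequality which holds for {\em every}
variety dominating the curve and which measures the failure of projective
normality. For each fixed $n\ge 3$ the inequality is sharp up to a constant
factor (see Theorem \ref{MAIN} and Corollary \ref{orders}). For instance, the
Hartshorne-Rao module of a smooth space curve covering a very general curve
of large genus $g$ has length at least $(g-1)^2/40000$, whatever the degree
of the covering.

\vskip 2mm
The paper is organized as follows. Section 2 introduces the invariants we
want to bound and contains an estimate for the growth of Hilbert functions.
In section 3 we show that, on a curve with a large first Laplace eigenvalue,
a vector bundle whose subsheaves have small slope has few sections, uniformly
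in the rank (Theorem \ref{curvesB}). The method of that section is not ours.
It goes back to P. Yang and S.-T. Yau \cite{YY} and to J.-P. Bourguignon,
P. Li and S.-T. Yau \cite{BLY}. It was extended to vector bundles by
C. Arezzo, A. Ghigi and A. Loi \cite{AGL}, and D. Abramovich \cite{Ab} used
its rank one case to bound the gonality of modular curves. Section 4 contains
the main argument. The graded pieces of a normal ring dominating a curve
generate vector bundles on that curve. As long as the slopes are small,
section 3 says that the ranks of these bundles are large. Once a large slope
has appeared, the Riemann-Roch theorem forces the Hilbert function to be
multiplied by a factor of order $g$ while the degree is multiplied by a
constant. A ring with few generators cannot grow so fast. In section 5 we
apply this to birational models and to arithmetically Cohen-Macaulay
varieties. Example \ref{abelian} shows that the Brill-Noether theory of line
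bundles would not suffice for the proof.

We do not determine the least $n$ for which a projectively normal subvariety
of $\PP^n$ dominates a very general curve. Its order of growth lies between
$\log g$ and $\sqrt{g}$, and the last section states a conjecture about it.

\vskip 4mm
{\bf Notation:} The ground field is $\CC$, and varieties are reduced and
irreducible. The letter $C$ always denotes a smooth projective curve of genus
$g\ge 2$. We call $C$ {\em very general} if its moduli point lies in no
proper closed subvariety of $M_g$ defined over $\overline{\QQ}$. A variety
$X$ {\em dominates} $Y$ if there is a dominant rational map from $X$ to $Y$.
The slope of a non-zero vector bundle $E$ on $C$ is $\mu(E)=\deg E/\rk E$.
For a complex matrix $S$ we write $S^*$ for the conjugate transpose and
$\|S\|^2=\tr (S^*S)$.

\section{Preliminaries}

Here we collect what we need about graded rings and about vector bundles on
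curves. General references are \cite{Ei} and \cite{HL}.

\vskip 2mm
By a {\em graded domain} we mean a finitely generated $\CC$-algebra
$A=\bigoplus_{t\ge 0}A_t$ which is a domain and has $A_0=\CC$. We do not
assume that $A$ is generated in degree one. Let $Q=\bigoplus_{t\in \ZZ}Q_t$
be the localization of $A$ at all non-zero homogeneous elements, so that
$Q_0$ is the function field of $\Proj (A)$. The normalization $\oA$ of $A$ is
a graded subring of $Q$. It is finite over $A$ and is again a graded domain
in the above sense. Hence the {\em conductor}
$\{a\in A\mid a\oA\subset A\}$ is a non-zero homogeneous ideal.

\begin{definition}
We denote by $j(A)$ the least degree of a non-zero homogeneous element of the
conductor. We put $\ell(A)=\dim_{\CC}\oA/A$, which may be infinite. We say
that $A$ {\em dominates} $C$ if there is an embedding $\CC(C)\subset Q_0$
over $\CC$. If $A$ is the homogeneous coordinate ring of a variety
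$X\subset \PP^n$, we write $j(X)$ and $\ell(X)$.
\end{definition}

\begin{remark}\label{rao}
Each of the equalities $j(X)=0$ and $\ell(X)=0$ is equivalent to the
projective normality of $X$. If $X$ is normal of positive dimension, then
$\oA=\bigoplus_t H^0(\cO_X(t))$, and $\oA/A$ is the deficiency module
$H^1_*(\cI_X)$. For a curve this is the Hartshorne-Rao module. So $\ell(X)$
is the length of this module, and $j(X)\le k$ if the module is annihilated by
all forms of degree $k$.
\end{remark}

For a graded domain $A$ and an integer $T\ge 1$ we put
$$H_A(T)=\sum_{0\le t<T}\dim A_t .$$

\begin{lemma}\label{growth}
If $A$ is generated by $n+1$ homogeneous elements of positive degree, then
$H_A(NT)\le N^{n+1}H_A(T)$ for all integers $N,T\ge 1$.
\end{lemma}

\begin{proof}
Write $A=\CC[x_0,\dots ,x_n]/I$, where the variables have the degrees of the
generators, and fix a monomial order. By Macaulay's theorem (\cite{Ei},
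Theorem 15.3), the monomials outside the initial ideal of $I$ form a
homogeneous basis of $A$. This set of monomials is closed under taking
divisors. Therefore
$$\prod x_i^{\alpha_i}\longmapsto \prod x_i^{\lfloor \alpha_i/N\rfloor}$$
sends basis monomials of degree $<NT$ to basis monomials of degree $<T$. Each
fiber of this map has at most $N^{n+1}$ elements.
\end{proof}

The next proposition is standard.

\begin{proposition}\label{bundles}
Let $E$ and $V$ be non-zero vector bundles on $C$.
\begin{itemize}
\item[(i)] $E$ has a semistable subbundle of slope at least $\mu(E)$.
\item[(ii)] If $V$ is semistable, $a\ge 0$, and $E$ is a quotient of a direct
sum of copies of $V^{\otimes a}$, then $\mu(E)\ge a\mu(V)$.
\item[(iii)] $h^0(E)\ge (\mu(E)-g+1)\rk E$.
\end{itemize}
\end{proposition}

\begin{proof}
For (i) take the first step of the Harder-Narasimhan filtration. Part (ii)
holds because tensor products of semistable bundles are semistable in
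characteristic zero (\cite{HL}, Theorem 3.1.4). Part (iii) follows from the
Riemann-Roch theorem.
\end{proof}

\section{Upper bound for the number of sections of a vector bundle}

Only one property of $C$ will be used in the later sections. We now state it
and exhibit curves which have it.

\begin{definition}
We say that $C$ satisfies {\em condition} (B) if $h^0(E)\le 2\rk E$ for every
vector bundle $E$ on $C$ all of whose non-zero subsheaves have slope at most
$(g-1)/12$.
\end{definition}

The Dirichlet integral $\int_C|\nabla u|^2$ of a smooth function $u$ depends
only on the complex structure. In a local coordinate $z=x+iy$ its integrand
is $(|u_x|^2+|u_y|^2)\,dx\,dy$. We will deduce (B) from an inequality
\begin{equation}\label{poincare}
\Lambda \int_C\Big|u-\int_C u\,d\nu\Big|^2d\nu\ \le\ \int_C|\nabla u|^2
\qquad \mbox{for all smooth } u:C\rightarrow \CC,
\end{equation}
where $\Lambda>0$ and $\nu$ is a Borel probability measure on $C$ without
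atoms.

\vskip 2mm
The test functions are obtained as in \cite{AGL}. Let $F$ be a vector bundle
of rank $\rho\ge 1$ which is generated by a subspace $W\subset H^0(F)$ of
dimension $w$. A basis of $W$ and a local frame of $F$ give a holomorphic
$\rho\times w$ matrix $S$ which has rank $\rho$ at every point. A change of
frame multiplies $S$ on the left by an invertible matrix. Hence
$$P=S^*(SS^*)^{-1}S$$
is a smooth function on all of $C$. Its values are Hermitian $w\times w$
projection matrices of rank $\rho$. The following lemma is a form of the
existence of balanced bases (cf. \cite{Wa}, \cite{AGL}). We prove it because
we need it for incomplete spaces of sections and for general measures.

\begin{lemma}\label{balanced}
Let $\nu$ be a probability measure on $C$ without atoms. Assume that every
subspace $0\ne W'\subsetneq W$ generates a subsheaf of rank greater than
$\rho\dim W'/w$. Then $W$ has a basis for which
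$\int_C P\,d\nu=(\rho/w)\,{\rm Id}$.
\end{lemma}

\begin{proof}
We may assume $w\ge 2$. Start with any basis and define, for
$T\in \SL_w(\CC)$,
$$\Psi(T)=\int_C\log \frac{\det (STT^*S^*)}{\det (SS^*)}\,d\nu .$$
The integrand does not depend on the frame and is smooth on
$C\times \SL_w(\CC)$. We claim that $\Psi$ attains a minimum. Since $\Psi(T)$
depends only on $TT^*$, it is enough to consider $T=e^{\xi}$ with $\xi$
Hermitian of trace zero.

Fix such a $\xi$ with $\|\xi\|=1$, and let $a_1\ge \dots \ge a_w$ be its
eigenvalues. After a unitary change of basis,
$\xi={\rm diag}(a_1,\dots ,a_w)$. For a subset $I\subset \{1,\dots ,w\}$ with
$\rho$ elements, let $S_I$ be the corresponding maximal minor of $S$ and put
$a_I=\sum_{i\in I}a_i$. The Cauchy-Binet formula gives
$$\det (Se^{2u\xi}S^*)=\sum_I|S_I|^2e^{2ua_I}\qquad (u\in \mathbb{R}).$$
So $u\mapsto \Psi(e^{u\xi})$ is convex and vanishes at $0$. By dominated
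convergence,
\begin{equation}\label{limit}
\lim_{u\rightarrow +\infty}\frac{\Psi(e^{u\xi})}{u}
=2\int_C\max \{a_I\mid S_I(p)\ne 0\}\,d\nu(p).
\end{equation}
Let $\rho_i$ be the rank of the subsheaf generated by the first $i$ basis
vectors, and let $J=\{i\mid \rho_i>\rho_{i-1}\}$, where $\rho_0=0$. The minor
$S_J$ vanishes at only finitely many points. By hypothesis $\rho_i>i\rho/w$
for $0<i<w$. As the $a_i$ are not all equal, we obtain
$$a_J=\sum_{i=1}^{w-1}(a_i-a_{i+1})\rho_i+a_w\rho
>\frac{\rho}{w}\Big(\sum_{i=1}^{w-1}(a_i-a_{i+1})\,i+wa_w\Big)
=\frac{\rho}{w}\sum_{i=1}^wa_i=0 .$$
Since $\nu$ has no atoms, the limit (\ref{limit}) is positive.

Thus $\Psi(e^{u_0\xi})>0$ for some $u_0>0$. By continuity and convexity,
$\Psi(e^{u\xi'})>0$ for all $\xi'$ near $\xi$ and all $u\ge u_0$. The sphere
$\|\xi\|=1$ is compact, so $\xi\mapsto \Psi(e^{\xi})$ is positive outside a
compact set. It vanishes at $0$, and the claim follows.

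Use a minimizing $T$ to change the basis of $W$. The function $\Psi$ attached
to the new basis has a minimum at the identity. Differentiating there, we get
$\int_C\tr (\xi P)\,d\nu=0$ for every Hermitian $\xi$ of trace zero. Hence
$\int_CP\,d\nu$ is a scalar matrix, and its trace is $\rho$.
\end{proof}

\begin{lemma}\label{energy}
For every basis of $W$, the entries $P_{ik}$ of $P$ satisfy
$$\sum_{i,k}\int_C|\nabla P_{ik}|^2=4\pi \deg F .$$
\end{lemma}

\begin{proof}
Let $z$ be a local coordinate, and put $S'=\partial_zS$ and $G=(SS^*)^{-1}$.
From $\partial_zS^*=0$ we get $\partial_zG=-GS'S^*G$, and so
$\partial_zP=S^*GS'({\rm Id}-P)$. Therefore
$$\|\partial_zP\|^2=\tr \big(GS'({\rm Id}-P)S'^*\big)
=\partial_{\bar z}\tr (GS'S^*)
=\partial_{\bar z}\partial_z\log \det (SS^*).$$
Since $P$ is Hermitian, it follows that
$$\sum_{i,k}|\nabla P_{ik}|^2=4\|\partial_zP\|^2
=(\partial_x^2+\partial_y^2)\log \sum_I|S_I|^2 .$$
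The minors $S_I$ represent sections which generate $\det F$. So the right
hand side, multiplied by $dx\,dy/4\pi$, is a first Chern form of $\det F$.
\end{proof}

\begin{proposition}\label{sections}
Assume that (\ref{poincare}) holds. Let $0\le m<\Lambda/4\pi$, and let $E$ be
a vector bundle on $C$ all of whose non-zero subsheaves have slope at most
$m$. Then
$$h^0(E)\le \frac{\rk E}{1-4\pi m/\Lambda}.$$
In particular, if $\Lambda\ge 4\pi(g-1)/6$, then $C$ satisfies {\rm (B)}.
\end{proposition}

\begin{proof}
We may assume $H^0(E)\ne 0$. For a non-zero subspace $W\subset H^0(E)$ let
$F_W\subset E$ be the subsheaf generated by $W$. It is locally free. Choose
$W$ so that $\dim W/\rk F_W$ is as large as possible and, subject to this,
$\dim W$ is as small as possible. Put $F=F_W$, $w=\dim W$ and $\rho=\rk F$.
Then $h^0(E)/\rk E\le w/\rho$, and the hypothesis of Lemma \ref{balanced} is
satisfied.

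Take the basis given by that lemma. Apply (\ref{poincare}) to each entry of
$P$ and add the results. At every point we have
$\|P-(\rho/w){\rm Id}\|^2=\rho-\rho^2/w$, so Lemma \ref{energy} gives
$$\Lambda\,\rho\,(1-\rho/w)\le 4\pi \deg F\le 4\pi m\rho .$$
Hence $\rho/w\ge 1-4\pi m/\Lambda$, which proves the inequality. For the last
assertion take $m=(g-1)/12$.
\end{proof}

We can now produce the curves we need. Let $\lambda_1(C)$ be the first
positive eigenvalue of the Laplacian of the hyperbolic metric on $C$.

\begin{theorem}\label{curvesB}
There is an integer $g_0$ such that each of the following curves satisfies
{\rm (B)}:
\begin{itemize}
\item[(i)] a curve with $\lambda_1(C)\ge 1/6$;
\item[(ii)] a modular curve of genus $g\ge 2$ attached to a congruence
subgroup of $\SL_2(\ZZ)$;
\item[(iii)] a very general curve of genus $g\ge g_0$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The hyperbolic area is $4\pi(g-1)$. So (\ref{poincare}) holds for the
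normalized area measure with $\Lambda=4\pi(g-1)\lambda_1(C)$, and Proposition
\ref{sections} applies.

(ii) Let $C^{\circ}\subset C$ be the quotient of the upper half plane by the
subgroup. By Selberg's theorem \cite{Se}, the spectrum of the Laplacian on
the orthogonal complement of the constants in $L^2(C^{\circ})$ is contained
in $[3/16,\infty)$. The orbifold $C^{\circ}$ is complete, and its area is
finite and at least $4\pi(g-1)$. A smooth function on $C$ is bounded and has
finite Dirichlet integral, so it lies in the form domain of this Laplacian.
Thus (\ref{poincare}) holds for the normalized area measure of $C^{\circ}$
with $\Lambda=4\pi(g-1)\cdot 3/16$. We conclude because $3/16>1/6$.

(iii) By \cite{WX}, Theorem 1, proved independently in \cite{LW}, for each
$\epsilon>0$ the Weil-Petersson probability that $\lambda_1>3/16-\epsilon$
tends to $1$ as $g\rightarrow \infty$. Hence there is a $g_0$ such that the
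subset $\{\lambda_1>1/6\}$ of $M_g(\CC)$ is non-empty for all $g\ge g_0$. It
is open in the classical topology, since $\lambda_1$ is continuous. By
Baire's theorem it contains a very general curve, and this curve satisfies
(B) by (i). Two very general points of $M_g(\CC)$ correspond to two
embeddings of the field $\overline{\QQ}(M_g)$ into $\CC$, so they are
conjugate under an automorphism of $\CC$. Conjugation preserves ranks,
degrees and dimensions of spaces of sections. Hence it preserves (B).
\end{proof}

\section{The conductor and the deficiency of a dominating variety}

In this section we bound $j(A)$ and $\ell(A)$ from below when $A$ dominates a
curve satisfying (B). Then we show that both bounds have the right order.

\vskip 2mm
Let $A$ be a graded domain, and fix an embedding $K=\CC(C)\subset Q_0$. Each
$Q_t$ is a vector space over $K$, and we regard it as a constant sheaf of
$\cO_C$-modules. A coherent subsheaf $E\subset Q_t$ is torsion free, so it is
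a vector bundle. Its rank is the dimension of its $K$-span, and
$H^0(E)=\bigcap_{p\in C}E_p$. Given coherent subsheaves $E\subset Q_t$ and
$E'\subset Q_{t'}$, we denote by $E\cdot E'$ the image of the multiplication
map $E\otimes E'\rightarrow Q_{t+t'}$.

Let $\cV$ be the set of discrete valuations attached to the height one primes
of $\oA$. For a closed point $p\in C$, let $\cV_p$ be the set of those
$v\in \cV$ which are non-negative on $\cO_{C,p}$.

\begin{definition}
An {\em admissible bundle of weight} $t\ge 0$ is a non-zero coherent subsheaf
$E\subset Q_t$ such that $v(s)\ge 0$ for all $p\in C$, all $s\in E_p$ and all
$v\in \cV_p$.
\end{definition}

\begin{lemma}\label{admissible}
Let $E$ and $E'$ be admissible bundles of weights $t$ and $t'$.
\begin{itemize}
\item[(i)] $H^0(E)\subset \oA_t$.
\item[(ii)] Every non-zero coherent subsheaf of $E$ is admissible. The
product $E\cdot E'$ is admissible of weight $t+t'$, and
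$\rk (E\cdot E')\ge \rk E$.
\item[(iii)] If $\oA_s\ne 0$, then the image $F_s$ of
$\oA_s\otimes_{\CC}\cO_C\rightarrow Q_s$ is admissible, and
$H^0(F_s)=\oA_s$.
\item[(iv)] There are admissible bundles of arbitrarily large slope.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $C$ is smooth and projective, the restriction of any $v\in \cV$ to
$K$ is either trivial or a positive multiple of the order of vanishing at a
point. So $\cV=\bigcup_p\cV_p$. A global section $s$ of $E$ therefore
satisfies $v(s)\ge 0$ for all $v\in \cV$. As $\oA$ is normal, $s$ belongs to
$\oA\cap Q_t=\oA_t$.

(ii) Admissibility is clear from the definition. For the rank, note that
multiplication by a non-zero element of the $K$-span of $E'$ embeds the
$K$-span of $E$ into that of $E\cdot E'$.

(iii) A valuation in $\cV_p$ is non-negative on $\cO_{C,p}$ and on $\oA_s$,
so $F_s$ is admissible. We have $\oA_s\subset H^0(F_s)$, and (i) gives the
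opposite inclusion.

(iv) Write a non-constant element of $K$ as $a/b$, where $a,b\in A_s$ for
some $s$. Then $L=a\,\cO_C+b\,\cO_C\subset F_s$ is a line bundle with two
independent sections, so $\deg L>0$. By (ii) and (iii), all positive powers
of $L$ are admissible.
\end{proof}

The next proposition is the key step. It says that there is a scale $\theta$
at which the Hilbert function of $\oA$ grows by a factor proportional to $g$.
We have no upper bound for $\theta$, and none will be needed.

\begin{proposition}\label{jump}
Assume that $C$ satisfies {\rm (B)} and that $A$ dominates $C$. Then there is
an integer $\theta\ge 1$ such that
$$H_{\oA}(N\theta)\ \ge\ \frac{(g-1)N(N-25)}{48}\,H_A(\theta)
\qquad \mbox{for all integers } N\ge 1 .$$
\end{proposition}

\begin{proof}
Put $m=(g-1)/12$. Let $\theta\ge 0$ be the least weight of an admissible
bundle of slope greater than $m$. It exists by Lemma \ref{admissible}(iv). By
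Proposition \ref{bundles}(i) there is a semistable admissible bundle $V$ of
weight $\theta$ with $\mu(V)>m$.

Let $s,a\ge 0$ be integers with $\oA_s\ne 0$. Consider the admissible bundle
$E=F_s\cdot V\cdots V$, with $a$ factors $V$. It has weight $s+a\theta$ and
rank at least $\rk F_s$. It is a quotient of
$\oA_s\otimes_{\CC}V^{\otimes a}$, so $\mu(E)\ge am$ by Proposition
\ref{bundles}(ii). If $am\ge g-1$, then Lemma \ref{admissible}(i) and
Proposition \ref{bundles}(iii) give
\begin{equation}\label{RR}
\dim \oA_{s+a\theta}\ \ge\ h^0(E)\ \ge\ (am-g+1)\rk F_s .
\end{equation}
If $\theta$ were $0$, then (\ref{RR}) with $s=0$ and $a$ large would
contradict $\oA_0=\CC$. Hence $\theta\ge 1$.

Now let $0\le s<\theta$ and $\oA_s\ne 0$. By the minimality of $\theta$,
every non-zero subsheaf of $F_s$ has slope at most $m$. Condition (B) gives
$$\dim A_s\le \dim \oA_s=h^0(F_s)\le 2\rk F_s .$$
Together with (\ref{RR}) this shows that
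\begin{equation}\label{piece}
\dim \oA_{s+a\theta}\ \ge\ \frac{g-1}{2}\Big(\frac{a}{12}-1\Big)\dim A_s
\qquad (0\le s<\theta,\ a\ge 0).
\end{equation}
Indeed, in the cases not covered above, namely $a<12$ or $\oA_s=0$, the right
hand side is not positive.

As $s$ runs from $0$ to $\theta-1$ and $a$ from $0$ to $N-1$, the integer
$s+a\theta$ takes each value from $0$ to $N\theta-1$ exactly once. We add the
corresponding inequalities (\ref{piece}) and use
$\sum_{a=0}^{N-1}(a/12-1)=N(N-25)/24$.
\end{proof}

Comparing this with Lemma \ref{growth} gives our main theorem.

\begin{theorem}\label{MAIN}
Let $C$ be a curve of genus $g$ satisfying {\rm (B)}, for instance one of the
curves of Theorem \ref{curvesB}. Let $n\ge 2$, and let $A$ be a graded domain
which is generated by $n+1$ homogeneous elements of positive degree and
dominates $C$.
\begin{itemize}
\item[(i)] We have
$$g\ \le\ 103\,\big(50\,(j(A)+1)\big)^{n-1}.$$
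\item[(ii)] If $n\ge 3$ and $g>192\cdot 50^{n-1}$, then
$$\ell(A)\ \ge\ \frac{(g-1)^{(n+1)/(n-1)}}{40000}.$$
\end{itemize}
In particular these bounds hold for every variety $X\subset \PP^n$ which
dominates $C$.
\end{theorem}

\begin{proof}
Let $\theta$ be as in Proposition \ref{jump}. Note that $H_A(\theta)\ge 1$.

(i) Put $j=j(A)$. Multiplication by a non-zero conductor element of degree
$j$ embeds $\oA_t$ into $A_{t+j}$ for all $t$. Since $\theta\ge 1$, Lemma
\ref{growth} gives
$$H_{\oA}(N\theta)\le H_A(N\theta+j)\le H_A((N+j)\theta)
\le (N+j)^{n+1}H_A(\theta).$$
We combine this with Proposition \ref{jump} and divide by $H_A(\theta)$:
$$(g-1)N(N-25)\le 48\,(N+j)^{n+1}.$$
Take $N=49(j+1)$. Then $N-25\ge 24(j+1)$ and $N+j\le 50(j+1)$, so
$$g-1\le \frac{48\cdot 50^2}{49\cdot 24}\,\big(50(j+1)\big)^{n-1}
=\frac{5000}{49}\,\big(50(j+1)\big)^{n-1}.$$
This implies (i), because $5000/49<102.1$ and $(50(j+1))^{n-1}\ge 50$.

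(ii) Put $x=((g-1)/192)^{1/(n-1)}\ge 50$ and $N=\lfloor x\rfloor$. Then
$N-25\ge N/2$ and $N^{n-1}\le (g-1)/192$. By Proposition \ref{jump} and Lemma
\ref{growth},
$$\ell(A)\ge H_{\oA}(N\theta)-H_A(N\theta)
\ge N^2\Big(\frac{g-1}{96}-N^{n-1}\Big)H_A(\theta)
\ge \frac{N^2(g-1)}{192}.$$
We have $N\ge 49x/50$. Since $n\ge 3$, we also have
$x^2\ge (g-1)^{2/(n-1)}/192$. It remains to observe that
$(49/50)^2/192^2>1/40000$.
\end{proof}

To see how good these bounds are, we compare them with an embedding of $C$
itself. We use the maximal rank theorem of E. Ballico and Ph. Ellia
(\cite{BE1}, \cite{BE2}, \cite{BE3}). It states that for $n\ge 3$ and
$d\ge g+n$, a general curve of genus $g$ has a non-special embedding of
degree $d$ in $\PP^n$ for which each restriction map
$H^0(\cO_{\PP^n}(t))\rightarrow H^0(\cO_C(t))$ is injective or surjective.

\begin{proposition}\label{upper}
Let $C$ be very general and $n\ge 3$. Put $d=g+n$ and
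$T=\lceil (n!\,d)^{1/(n-1)}\rceil$. Then there is an embedding
$C\subset \PP^n$ with $j(C)\le T$ and $\ell(C)\le dT^2/2$.
\end{proposition}

\begin{proof}
Take an embedding of degree $d$ as above. For $t\ge T$ we have
$$\binom{t+n}{n}\ge \frac{t^n}{n!}\ge td\ge td+1-g=h^0(\cO_C(t)),$$
so the restriction map in degree $t$ is surjective. Thus $H^1_*(\cI_C)$ is
concentrated in the degrees $1,\dots ,T-1$, and its piece of degree $t$ has
dimension at most $td$. Now use Remark \ref{rao}.
\end{proof}

Denote by $j_n(C)$ and $\ell_n(C)$ the minima of $j(X)$ and of $\ell(X)$ over
all varieties $X\subset \PP^n$ which dominate $C$.

\begin{corollary}\label{orders}
For every $n\ge 3$ there are constants $c_n,c'_n>0$ such that every very
general curve $C$ of sufficiently large genus $g$ satisfies
$$c_n\,g^{\frac{1}{n-1}}\le j_n(C)\le c'_n\,g^{\frac{1}{n-1}}
\qquad \mbox{and}\qquad
c_n\,g^{\frac{n+1}{n-1}}\le \ell_n(C)\le c'_n\,g^{\frac{n+1}{n-1}}.$$
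\end{corollary}

\begin{proof}
Combine Theorem \ref{curvesB}(iii), Theorem \ref{MAIN} and Proposition
\ref{upper}.
\end{proof}

So in a fixed projective space, replacing a very general curve by a covering,
or by a dominating variety of higher dimension, lowers these two invariants
by at most a constant factor.

\begin{remark}
Let $\Gamma\subset \PP^n$ be a smooth curve covering a curve $C$ which
satisfies (B). If $\Gamma$ is arithmetically Buchsbaum, then $j(\Gamma)\le 1$
and so $g\le 103\cdot 100^{n-1}$. Moreover, linked curves have the same
Hartshorne-Rao module up to duality and shift \cite{Mi}. Hence $g$ is also
bounded if $\Gamma$ belongs to a fixed liaison class of curves in $\PP^n$.
\end{remark}

\section{Non-existence of projectively normal models}

We now specialize to rings with trivial conductor and return to the problem
stated in the introduction.

\begin{theorem}\label{normal}
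Let $C$ be a very general curve of genus $g\ge g_0$, a modular curve as in
Theorem \ref{curvesB}(ii), or any other curve satisfying {\rm (B)}. If a
projectively normal variety $X\subset \PP^n$ dominates $C$, then
$$n\ \ge\ 1+\frac{\log (g/103)}{\log 50}.$$
The same inequality holds if $C$ is dominated by a normal graded domain with
$n+1$ homogeneous generators of arbitrary positive degrees.
\end{theorem}

\begin{proof}
If a graded domain has at most two generators, then $Q_0$ is $\CC$ or a
rational function field in one variable, so it does not contain $\CC(C)$.
Hence $n\ge 2$, and Theorem \ref{MAIN}(i) applies with $j(A)=0$.
\end{proof}

\begin{corollary}\label{models}
For all integers $m\ge 2$ and $n\ge 2$ there is a smooth projective variety
$Y$ of dimension $m$, defined over $\QQ$, which is not dominated by any
projectively normal subvariety of $\PP^n_{\CC}$. In particular, $Y$ has no
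projectively normal birational model in $\PP^n_{\CC}$. One can take $Y$ to be
ruled, and one can also take $Y$ with ample canonical bundle.
\end{corollary}

\begin{proof}
The genus of $X_0(N)$ tends to infinity with $N$. Let $C=X_0(N)$ have genus
greater than $103\cdot 50^{n-1}$, and take $Y=C\times \PP^{m-1}$ or $Y=C^m$.
A variety which dominates $Y$ dominates $C$, so Theorem \ref{normal} applies.
\end{proof}

For arithmetically Cohen-Macaulay varieties the ambient dimension can be
replaced by the codimension.

\begin{corollary}\label{acm}
Let $C$ satisfy {\rm (B)}. If a normal, arithmetically Cohen-Macaulay variety
$X$ of codimension $c$ in some projective space dominates $C$, then
$g\le 103\cdot 50^{c}$.
\end{corollary}

\begin{proof}
We have $c\ge 1$, since a projective space does not dominate $C$. The
singular locus of $X$ has codimension at least two. By Bertini's theorem, a
general linear subspace $\PP^{c+1}$ therefore meets $X$ in a smooth
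irreducible curve $\Gamma$. This curve is arithmetically Cohen-Macaulay, so
it is projectively normal by Serre's criterion. Two general points of $X$ lie
on such a curve. Hence the rational map from $X$ to $C$ is not constant on a
general $\Gamma$. Now apply Theorem \ref{normal} to
$\Gamma\subset \PP^{c+1}$.
\end{proof}

\begin{example}
Corollary \ref{acm} applies to normal complete intersections. This gives the
surfaces predicted in \cite{NM}, Remark 2.3. By \cite{HE} it also applies to
all normal varieties which are defined by the minors of a given size of a
homogeneous matrix and have the expected codimension. For instance, if
$X_0(N)$ has genus greater than $257500$, then it is not covered by any
smooth curve in $\PP^3$ defined by the maximal minors of a homogeneous
$t\times (t+1)$ matrix, whatever $t$ and the degrees of the entries may be.
\end{example}

Some hypothesis on $C$ is needed in Theorem \ref{normal}, since smooth plane
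curves are projectively normal. The last example shows that large gonality is
not enough.

\begin{example}\label{abelian}
Let $C$ be a smooth curve of genus $g\ge 2$ on an abelian surface $Y$. We
claim that $C$ has an \'etale covering which is a projectively normal curve
in $\PP^8$.

There are a principally polarized abelian surface $(B,\Theta)$ and an isogeny
$\pi:Y\rightarrow B$ with $\cO_Y(C)\cong \pi^*\Theta$ (\cite{BL}, Proposition
4.1.2). Choose an isogeny $\pi':B\rightarrow Y$ such that $\pi\pi'$ is
multiplication by a positive integer $k$. Then $\Gamma=\pi'^{-1}(C)$ is
smooth and numerically equivalent to $k^2\Theta$. Being ample, it is
connected. Let $L$ be a general line bundle numerically equivalent to
$3\Theta$. By Koizumi's theorem (\cite{BL}, Theorem 7.3.1), $L$ embeds $B$ in
$\PP^8$ as a projectively normal surface. For every $t\ge 0$ the line bundle
$L^{t}(-\Gamma)$ is ample, anti-ample, or a non-trivial element of
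$\Pic^0(B)$. In each case its first cohomology group vanishes. So
$H^0(B,L^t)\rightarrow H^0(\Gamma,L^t|_{\Gamma})$ is surjective, which proves
the claim.

A general curve in the primitive linear system of a general
$(1,g-1)$-polarized abelian surface is Brill-Noether general (see
\cite{KLM}). Hence condition (B) in Theorem \ref{normal} cannot be replaced
by Brill-Noether generality for line bundles.
\end{example}

\section{Conjecture}

Corollary \ref{orders} gives the exact orders of growth when $n$ is fixed. It
does not locate the value of $n$ at which $j_n(C)$ becomes zero. By E.
Larson's maximal rank theorem \cite{La}, a general curve of genus $g$ has a
projectively normal embedding in $\PP^n$ with $n=O(\sqrt{g})$, while Theorem
\ref{normal} gives a lower bound of order $\log g$. In Corollary \ref{orders}
dominating varieties gain only a constant factor over the curve itself, and
we expect the same here.

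\begin{conjecture}
There is a constant $c>0$ such that $n\ge c\sqrt{g}$ for every projectively
normal variety $X\subset \PP^n$ which dominates a very general curve of genus
$g$.
\end{conjecture}

For complete intersections we expect that no value of $n$ is large enough.
Corollary \ref{acm} proves the following statement only for complete
intersections of codimension less than $\log (g/103)/\log 50$.

\begin{conjecture}
A very general curve of sufficiently large genus is not dominated by a normal
complete intersection in any projective space.
\end{conjecture}

\end{document}
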